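\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathscr F}
\newcommand{\DD}{\mathscr D}
\newcommand{\UU}{\mathcal U}
\newcommand{\uu}{\boldsymbol u}
\newcommand{\vv}{\boldsymbol v}
\newcommand{\ww}{\boldsymbol w}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dup}{\overline D}
\newcommand{\Dlo}{\underline D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{$L^2$-Gradient Flows of Shapes for Spectral Functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

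\begin{document}

\begin{abstract}
We construct the gradient flow of
$\FF(\Omega)=\varphi(\lambda_1(\Omega),\dots,\lambda_J(\Omega))+|\Omega|$
with respect to the $L^2$ norm of the normal velocity. Here $\lambda_j$ are the Dirichlet eigenvalues and $\partial_j\varphi>0$. Starting from any bounded open subset of $\R^n$, $n\ge2$, a subsequence of the Minimizing Movement scheme converges to a global evolution of open sets. At almost every time the eigenvalues and eigenfunctions converge to those of the limit set. Thus they do not relax to those of a capacitary measure, although there is no perimeter term and no geometric constraint.

Under a compatibility condition on $\varphi$, satisfied by all symmetric functions, the limit solves Hadamard's law
\[
V=\sum_{i=1}^J\partial_i\varphi(\lambda_1,\dots,\lambda_J)\,|\nabla u_i|^2-1
\]
in a viscosity sense. It coincides with a connected classical solution as long as this exists and has simple eigenvalues. For the first eigenvalue, every trajectory approaches finite unions of equal balls as $t\to\infty$, and a single ball below an explicit energy level. The main tool is a Hardy inequality generated by the flow itself.
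\end{abstract}

\maketitle

\section{Introduction}

The static theory of shape optimization for Dirichlet eigenvalues is well developed, see \cite{Henrot}. Much less is known about the descent process which should lead from a given set to an optimal one. For the functional
\begin{equation}\label{eq:F}
\FF(\Omega)=\varphi(\lambda_1(\Omega),\dots,\lambda_J(\Omega))+|\Omega|,
\end{equation}
Hadamard's formula shows that steepest descent in $L^2(\partial\Omega)$ moves the boundary with outer normal velocity
\begin{equation}\label{eq:law}
V=\sum_{i=1}^J\partial_i\varphi(\lambda_1(\Omega),\dots,\lambda_J(\Omega))\,|\nabla u_i|^2-1,
\end{equation}
where the $u_i$ are orthonormal eigenfunctions. This is the prototype of the descent methods used in computations \cite{Oudet,DMNV}. A global theory for \eqref{eq:law} has to allow changes of topology. It cannot rest on an inclusion principle, and no perimeter term provides compactness. The main danger is relaxation: sets with many small holes may converge to a capacitary measure instead of a set.

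Bucur, Buttazzo and Stefanelli \cite{BBS} built Minimizing Movements of capacitary measures, with an example in which the scheme leaves the class of sets at the first step. For monotone functionals they also obtained evolutions of quasi-open sets, without a law for the boundary. Holle \cite{Holle} obtained Minimizing Movements for the first eigenvalue under constraints such as convexity or a uniform cone condition. Mazzoleni and Savar\'e \cite{MS} singled out the choice of a metric and a topology for a flow of shapes as an open issue. They replaced sets by Schr\"odinger potentials, and identified the equation of the $L^2$-gradient flow in that setting.

Similar laws, driven by one positive function, have been studied for other energies. Cardaliaguet and Ley \cite{CL} treated an exterior Bernoulli flow, which has an inclusion principle. For the quasi-static droplet model, Grunewald and Kim \cite{GK} constructed weak solutions. Convergence to equilibrium in that model was proved by Feldman and Kim \cite{FK} under a strong star-shapedness condition, and by Feldman \cite{Feldman} for solutions that remain regular. To our knowledge, no global existence result for \eqref{eq:law} from general data was available, even for $J=1$.

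\paragraph{\bf Gradient flows of shapes.}
We return to sets, and use the dissipation introduced for mean curvature flow in \cite{ATW,LS}. The topology is uniform convergence of signed distance functions. For every bounded open initial set we prove the following.
\begin{enumerate}[(1)]
\item A global flow of open sets exists, and the eigenvalues and eigenfunctions do not relax (Theorem \ref{thm:existence}).
\item The flow solves \eqref{eq:law} in a viscosity sense (Theorem \ref{thm:law}) and agrees with classical solutions (Theorem \ref{thm:classical}). Its first variation tends to zero in an integral sense (Theorem \ref{thm:critical}).
\item For $\FF=\lambda_1+|\cdot|$ its limit points as $t\to\infty$ are finite unions of equal balls (Theorem \ref{thm:balls}).
\end{enumerate}

\paragraph{\bf A dynamic Hardy inequality.}
Let $d(x,t)$ be the distance from $x$ to the complement of $\Omega(t)$. Formally, $\partial_td$ is the velocity at the nearest boundary point. We show that
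\[
\partial_t d\ \ge\ c\,\frac{u_1^2+\dots+u_J^2}{d^2}-C\qquad\text{in }\Omega(t).
\]
Hence $d+Ct$ is monotone, which gives compactness. Moreover $u_i/d$ is bounded in $L^2$ in space-time, which forces limits of eigenfunctions to belong to $H^1_0$ of the limit set. For a positive eigenfunction the inequality comes from Hopf's lemma. For the others we use the monotonicity theorem of \cite{CJK}, in the way it enters the Lipschitz estimates of \cite{BHP,BMPV}.

Several other ideas are borrowed. Formulating a geometric law through the distance function goes back to \cite{Soner}, see also \cite{CMP}. The comparison arguments of Section \ref{sec:step} descend from \cite{AC}, and viscosity conditions for vectors of eigenfunctions appear in \cite{KL,MTV}. Lemma \ref{le:ritz}(b) is a matrix version of the superdifferentiability theorem of \cite{MS}. The long-time analysis uses reflections as in \cite{FK}, and Brock's continuous symmetrization \cite{Brock}. The latter was applied to overdetermined problems in \cite{BH} and to a gradient flow in \cite{CHVY}. Theorem \ref{thm:balls} parallels the result of \cite{JN} for volume preserving mean curvature flow.

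\paragraph{\bf Plan of the paper.}
Section \ref{sec:notation} fixes the assumptions and Section \ref{sec:main} states the results. Section \ref{sec:step} studies one step of the scheme, and Section \ref{sec:estimates} collects the estimates for discrete solutions. The passage to the limit is carried out in Section \ref{sec:convergence}. Section \ref{sec:balls} treats the long-time behaviour for $\lambda_1$. Two appendices contain auxiliary facts on Ritz values and on barriers.

\section{Notation and assumptions}\label{sec:notation}

\subsection*{2.A Sets and distances}
Let $n\ge2$ and let $\mathcal O$ be the class of nonempty bounded open subsets of $\R^n$. We write $a_\pm=\max(\pm a,0)$ and
\[
d_A=\dist(\cdot,\R^n\setminus A),\qquad b_A=\dist(\cdot,A)-d_A .
\]
The signed distance $b_A$ is $1$-Lipschitz. For $F\in\mathcal O$ and measurable $A$ we put
\[
\DD(A,F)=\int_{A\triangle F}|b_F|=\int_Ab_F-\int_Fb_F .
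\]
An open set is \emph{saturated} if it contains every ball that it contains up to a null set. Every open set lies in a saturated one of the same measure.

\subsection*{2.B Functionals of the first $J$ eigenvalues}
Let $\Lambda^J=\{0<\lambda_1\le\dots\le\lambda_J\}$. We always assume that $\varphi\in C^1(\Lambda^J)$ and
\begin{equation}\label{eq:phi}
\varphi\ge0,\qquad \partial_i\varphi>0\ \ (1\le i\le J),\qquad
\lim_{r\to\infty}\varphi(\eps,\dots,\eps,r)=\infty\ \ \text{for every }\eps>0 .
\end{equation}
For an open set $A$ of finite measure, $\bl(A)\in\Lambda^J$ is the vector of its first $J$ Dirichlet eigenvalues. We denote by $\UU(A)$ the set of corresponding orthonormal systems $\uu=(u_1,\dots,u_J)$ of eigenfunctions, extended by zero. With $\uu$ we associate
\[
p_i=\partial_i\varphi(\bl(A)),\qquad U=(\sqrt{p_1}\,u_1,\dots,\sqrt{p_J}\,u_J).
\]
Thus \eqref{eq:law} reads $V=|\nabla U|^2-1$.

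We fix $\Omega_0\in\mathcal O$. Unless stated otherwise, the positive constants $C,c,\tau_0$ depend only on $n$, $\varphi$ and $\FF(\Omega_0)$. If $\FF(A)\le\FF(\Omega_0)$, the Faber--Krahn inequality and \eqref{eq:phi} confine $\bl(A)$ to a compact subset of $\Lambda^J$. In particular $c\le p_i\le C$. The eigenfunctions satisfy $-\Delta|u_i|\le\lambda_i|u_i|$ in $\R^n$, and the standard consequences are
\begin{equation}\label{eq:sub}
|U|\le C,\qquad \Delta|U|\ge-C,\qquad \Delta(\xi\cdot U)_\pm\ge-C\quad\text{in }\R^n
\end{equation}
for every unit vector $\xi\in\R^J$.

For linearly independent $\vv=(v_1,\dots,v_J)\in H^1(\R^n)^J$ let
$\mathsf M_{ij}=\int v_iv_j$ and $\mathsf K_{ij}=\int\nabla v_i\cdot\nabla v_j$.
The \emph{Ritz values} of $\vv$ are the ordered eigenvalues of $\mathsf M^{-1}\mathsf K$, and $\Phi(\vv)$ is the value of $\varphi$ at them. A pair $(A,\vv)$ is \emph{admissible} if $A$ is measurable, $|A|<\infty$, and $\vv=0$ a.e.\ outside $A$.

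\subsection*{2.C Additional compatibility}
To identify the law of motion we will assume, as in \cite{MS}, that
\begin{equation}\label{eq:comp}
\lambda_k=\lambda_{k+1}\quad\Longrightarrow\quad\partial_k\varphi(\bl)\ge\partial_{k+1}\varphi(\bl)\qquad(1\le k<J).
\end{equation}
This holds for all symmetric functions. Examples satisfying both \eqref{eq:phi} and \eqref{eq:comp} are $\prod_j\lambda_j$, $\sum_j\lambda_j^q$ with $q>0$, and $\sum_ja_j\lambda_j$ with $a_1\ge\dots\ge a_J>0$.

\subsection*{2.D One-sided slopes}
Let $y\in\R^n$, let $e$ be a unit vector, and write $s=e\cdot z$. For a scalar or vector function $U$ we define two slopes, by inequalities required for a.e.\ small $z$:
\begin{itemize}
\item $\Dup_eU(y)$ is the infimum of the $a>0$ such that $|U(y+z)|\le(as+o(|z|))_+$;
\item $\Dlo_eU(y)$ is the supremum of the $a>0$ such that, for some unit vector $\xi$ and some $a'\in[0,a)$,
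\[
\xi\cdot U(y+z)\ge as_+-a's_--o(|z|).
\]
\end{itemize}
Here $\inf\emptyset=\infty$ and $\sup\emptyset=0$. If $A$ is smooth near $y\in\partial A$, with inner normal $e$, both slopes of its weighted eigenfunctions equal $|\nabla U(y)|$.

\section{Main results}\label{sec:main}

Given a step $\tau>0$, set $\Omega^0_\tau=\Omega_0$. Let $\Omega^{k+1}_\tau$ be a saturated minimizer of
\begin{equation}\label{eq:scheme}
E\mapsto\FF(E)+\frac1\tau\DD(E,\Omega_\tau^k)
\end{equation}
among nonempty open sets of finite measure. We will see that for $\tau\le\tau_0$ such minimizers exist and belong to $\mathcal O$. We fix any $\uu_\tau^k\in\UU(\Omega_\tau^k)$, and write $\Omega_\tau(t)$ and $\uu_\tau(t)$ for the values at $k=\lceil t/\tau\rceil$.

\begin{definition}[Generalized Minimizing Movements]
A function $b:\R^n\times[0,\infty)\to\R$ belongs to $\mathrm{GMM}(\Omega_0)$ if, along a sequence $\tau\downarrow0$, we have $b_{\Omega_\tau(t)}\to b(\cdot,t)$ uniformly in $\R^n$ for every $t\ge0$. We set
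\[
\Omega(t)=\{b(\cdot,t)<0\},\qquad K(t)=\{b(\cdot,t)\le0\}.
\]
\end{definition}

Then $b(\cdot,t)=\dist(\cdot,K(t))-d_{\Omega(t)}$. If $b(x,t)\neq0$, a \emph{foot point} of $x$ is a point $y$ with $|x-y|=|b(x,t)|$ which lies outside $\Omega(t)$ if $b(x,t)<0$, and in $K(t)$ if $b(x,t)>0$. Its \emph{inner normal} is $e=(y-x)/b(x,t)$. We also put $g(r)=r^3/(1+r^2)$.

\begin{theorem}[Existence and absence of relaxation]\label{thm:existence}
Assume \eqref{eq:phi} and let $\Omega_0\in\mathcal O$. Then $\mathrm{GMM}(\Omega_0)$ is not empty. Each of its elements has the following properties, after passing to a subsequence of the steps.
\begin{enumerate}[\rm(1)]
\item For every $t$, $\Omega(t)\in\mathcal O$ and $K(t)$ is compact. For every $x$, the functions $b_-(x,t)+t$ and $g(b_+(x,t))+Ct$ are nondecreasing in $t$.
\item For a.e.\ $t$ we have $\bl(\Omega_\tau(t))\to\bl(\Omega(t))$. Moreover $\uu_\tau(t)$ is relatively compact in $H^1(\R^n)^J$, and its limit points belong to $\UU(\Omega(t))$.
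\item The limit $\mathcal E(t)=\lim\FF(\Omega_\tau(t))$ exists for every $t$ and is nonincreasing. For a.e.\ $t$,
\[
\FF(\Omega(t))\le\mathcal E(t)\le\FF(\Omega(t))+|K(t)\setminus\Omega(t)| .
\]
\end{enumerate}
\end{theorem}

In the remaining statements we also assume \eqref{eq:comp}, and $b\in\mathrm{GMM}(\Omega_0)$.

\begin{theorem}[Law of motion]\label{thm:law}
For every $x$ and a.e.\ $t$ with $b(x,t)\ne0$, there are $\uu\in\UU(\Omega(t))$ and a foot point $y$, with inner normal $e$, such that
\begin{align*}
-\partial_tb(x,t)&\ge\big(\Dlo_eU(y)\big)^2-1&&\text{if }b(x,t)<0,\\
-\partial_tb(x,t)&\le\big(\Dup_eU(y)\big)^2-1&&\text{if }b(x,t)>0 .
\end{align*}
\end{theorem}

\begin{remark}
For a smooth evolution, $-\partial_tb(x,t)$ is the normal velocity at $y$, so these inequalities are the two halves of \eqref{eq:law}. By Theorem \ref{thm:existence}(1), the singular part of $\partial_tb$ has the sign that they require. If $\lambda_1<\dots<\lambda_{J+1}$, the slopes do not depend on the choice of $\uu$. In general, $\uu$ may depend on $x$.
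\end{remark}

\begin{theorem}[Agreement with classical solutions]\label{thm:classical}
Let $S(t)$, $t\in[0,T]$, be a smooth family of smooth bounded connected open sets with $\lambda_1<\dots<\lambda_{J+1}$. Suppose that it solves \eqref{eq:law} and $S(0)=\Omega_0$. Then for small $\tau$ every discrete solution satisfies
\[
\|b_{\Omega_\tau^k}-b_{S(k\tau)}\|_\infty\le C_S\,\tau\qquad(k\tau\le T).
\]
In particular $\Omega(t)=S(t)$ and $K(t)=\overline{S(t)}$ for $t<T$.
\end{theorem}

For $\uu\in\UU(A)$, $\chi\in L^\infty(\R^n)$ and $X\in C^\infty_c(\R^n;\R^n)$, define the first variation
\[
\delta\FF(\uu,\chi)[X]=\int\chi\dv X+\sum_ip_i\int\Big((|\nabla u_i|^2-\lambda_iu_i^2)\dv X-2\nabla u_i\cdot DX\,\nabla u_i\Big).
\]
For smooth $A$ and $\chi=1_A$ it equals $\int_{\partial A}(1-|\nabla U|^2)\,X\cdot\nu$.

\begin{theorem}[Asymptotic criticality]\label{thm:critical}
There is $\rho\ge0$ with $\int_0^\infty\rho\le2\FF(\Omega_0)$ and the following property. For a.e.\ $t$ there are $\uu\in\UU(\Omega(t))$ and $\chi$, with $1_{\Omega(t)}\le\chi\le1_{K(t)}$, such that
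\[
|\delta\FF(\uu,\chi)[X]|\le C\big(\sqrt{\rho(t)}+\rho(t)\big)\|X\|_\infty\qquad\text{for every }X.
\]
\end{theorem}

Finally let $\FF=\lambda_1+|\cdot|$, and let $e_1$ be its minimum, attained at the balls of radius $r_1$. Put
\[
r_N=\Big(\frac{2\lambda_1(B_1)}{nN|B_1|}\Big)^{1/(n+2)},\qquad e_N=N^{2/(n+2)}e_1 .
\]
Then $e_N$ is the energy of $N$ disjoint balls of radius $r_N$.

\begin{theorem}[Convergence to balls]\label{thm:balls}
Let $\FF=\lambda_1+|\cdot|$. There is an integer $N\ge1$ such that $\mathcal E(t)$ and $\FF(\Omega(t))$ tend to $e_N$ as $t\to\infty$. Every sequence $t_m\to\infty$ has a subsequence along which
\[
|\Omega(t_m)\triangle G|\to0,\qquad \|d_{\Omega(t_m)}-d_G\|_\infty\to0,
\]
where $G$ is a union of $N$ disjoint open balls of radius $r_N$. If $N=1$, which is the case when $\FF(\Omega_0)<e_2$, then
\[
\lim_{t\to\infty}\ \inf_z\|b(\cdot,t)-b_{B_{r_1}(z)}\|_\infty=0 .
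\]
\end{theorem}

\begin{remark}[What is not proved]
Assumption \eqref{eq:phi} excludes $\varphi=\lambda_k$ for $k\ge2$. After a singularity we do not prove uniqueness, nor that $K(t)\setminus\Omega(t)$ is a null set. In Theorem \ref{thm:balls} we do not exclude $N\ge2$ for large energies, and the centres of the balls may depend on the sequence.
\end{remark}

\section{The incremental problem}\label{sec:step}

In this section $F\in\mathcal O$ satisfies $\FF(F)\le\FF(\Omega_0)$, $\tau\le\tau_0$, and
\[
Q=1+b_F/\tau .
\]
Up to an additive constant, $\FF(E)+\tau^{-1}\DD(E,F)$ equals $\varphi(\bl(E))+\int_EQ$.

\subsection{Existence and growth of the eigenfunctions}

\begin{lemma}\label{le:exist}
There is a saturated minimizer. For every such minimizer $E$ and every $\uu\in\UU(E)$ the following hold.
\begin{enumerate}[\rm(a)]
\item $(E,\uu)$ minimizes $\Phi(\vv)+\int_AQ$ among admissible pairs.
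\item $\uu$ is continuous and vanishes outside $E$. Moreover $\{Q<0\}\subset E$, and $\uu\ne0$ a.e.\ in $E\cap\{Q>0\}$.
\item If $h$ is the harmonic replacement of $u_j$ in a ball $B_r$ with $r\le c$, then
\[
\int_{B_r}|\nabla(u_j-h)|^2\le C\int_{B_r\setminus E}Q+Cr^{n+2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first minimize among admissible pairs. We may take $\vv$ orthonormal and assume $\Phi(\vv)+|A|+\tau^{-1}\DD(A,F)\le\FF(F)$. Then $\vv$ is bounded in $H^1$, and $|A\setminus B_R|\to0$ uniformly as $R\to\infty$. By Sobolev's inequality, a subsequence of a minimizing sequence converges in $L^2$ and a.e.\ to an orthonormal system $\uu$. The Ritz values are lower semicontinuous. So Fatou's lemma shows that $(\{\uu\ne0\}\cup\{Q<0\},\uu)$ is a minimizer.

Let $(A,\uu)$ be any minimizer, with $\mathsf M=I$ and $\mathsf K$ diagonal with ordered entries. Up to null sets, $\{Q<0\}\subset A$ and $A\cap\{Q>0\}\subset\{\uu\neq0\}$. Let $H(A)$ be the space of $H^1$ functions vanishing a.e.\ outside $A$. Since $\varphi$ is strictly increasing, the Ritz values of $\uu$ are the first $J$ eigenvalues $\lambda_i$ of the Dirichlet form on $H(A)$. Hence the $u_i$ are eigenfunctions, and \eqref{eq:sub} holds for them.

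Let $\lambda_i'\le\lambda_i$ be the eigenvalues on $H(A\cup B_r)$. Minimality and \eqref{eq:phi} give
\[
c\sum_i(\lambda_i-\lambda_i')\le\int_{B_r\setminus A}Q .
\]
Replace $u_j$ by $u_j+\phi$, where $\phi=(h-u_j)1_{B_r}$. For the new system $|\mathsf M-I|\le C\|\phi\|_1\le Cr^n$, so
\[
\sum_i\lambda_i'\le\tr(\mathsf M^{-1}\mathsf K)\le\sum_i\lambda_i-\|\nabla\phi\|_2^2+C\|\phi\|_1 .
\]
Since $\|\phi\|_1\le Cr^{1+n/2}\|\nabla\phi\|_2$, we obtain (c) with $A$ in place of $E$. As $Q$ is locally bounded, Morrey's Dirichlet growth argument shows that $\uu$ is continuous.

The set $\{\uu\ne0\}\cup\{Q<0\}$ is therefore open, and $\uu$ belongs to its space $H^1_0$. So the problem among open sets has the same minimum, attained at this set and at its saturation. This gives (a) for every minimizer. Saturation turns the inclusions $\{\uu\ne0\}\subset E$ and $\{Q<0\}\subset E$, known up to null sets, into true inclusions.
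\end{proof}

We fix $E$ and $\uu$ as in the lemma for the rest of the section.

\begin{lemma}[Linear growth]\label{le:growth}
Let $u=u_j$ and $u(y)=0$. Put $q=Q(y)\ge 0$ if $y\notin E$, and $q=0$ if $y\in E$. Then
\[
\limsup_{r\to0}\ r^{-1}\sup_{B_r(y)}|u|\le C\sqrt{1+q}.
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle_r$ denote the mean over $B_r(y)$. A harmonic function has the same mean on $B_r(y)$ and on $B_{r/2}(y)$. So Lemma \ref{le:exist}(c) and Poincar\'e's inequality give $|\langle u\rangle_r-\langle u\rangle_{r/2}|\le Cr(\sqrt q+o(1))$. Summing over dyadic radii,
\[
|\langle u\rangle_r|\le Cr(\sqrt q+o(1)).
\]
We now use the theorem of Caffarelli, Jerison and Kenig \cite{CJK}. If $v_1,v_2\ge0$ are continuous in $B_1$, $v_1v_2=0$ and $\Delta v_i\ge-1$, then for $r\le1/2$
\[
\prod_{i=1}^2\frac1{r^2}\int_{B_r}\frac{|\nabla v_i|^2}{|z|^{n-2}}\le C_n\big(1+\|v_1\|^2_{L^2(B_1)}+\|v_2\|^2_{L^2(B_1)}\big)^2 .
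\]
By \eqref{eq:sub} it yields $\langle|\nabla u_+|^2\rangle_r\langle|\nabla u_-|^2\rangle_r\le C$. Since $u_+u_-=0$, the Cauchy--Schwarz and Poincar\'e inequalities give
\[
\langle u_+\rangle_r\langle u_-\rangle_r=-\big\langle(u_+-\langle u_+\rangle_r)(u_--\langle u_-\rangle_r)\big\rangle_r\le Cr^2 .
\]
Hence $\langle|u|\rangle_r^2=\langle u\rangle_r^2+4\langle u_+\rangle_r\langle u_-\rangle_r\le Cr^2(1+q+o(1))$. We conclude because $\Delta|u|\ge-C$.
\end{proof}

\begin{proposition}[Pointwise Hardy inequality]\label{pr:hardy}
For every $x\in E$,
\begin{equation}\label{eq:hardy}
\frac{|\uu(x)|^2}{d_E(x)^2}\le C\Big(2+\frac{b_F(x)+d_E(x)}\tau\Big).
\end{equation}
\end{proposition}

\begin{proof}
Put $\bar q=1+(b_F(x)+d_E(x))/\tau$. Every $y\notin E$ with $|x-y|=d_E(x)$ satisfies $0\le Q(y)\le\bar q$.

Suppose, say, that $u_j(x)>0$. Let $y$ be a zero of $u_j$ nearest to $x$, and put $r=|x-y|\le d_E(x)\le C$. Harnack's inequality and Hopf's barrier in $B_r(x)$ give
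\[
u_j(z)\ge c\,u_j(x)\,|z-y|/r\qquad\text{for $z$ on the segment from $y$ to $x$}.
\]
Either $y\in E$, or $r=d_E(x)$. In both cases Lemma \ref{le:growth} applies with $q\le\bar q$. Thus $u_j(x)/d_E(x)\le u_j(x)/r\le C\sqrt{1+\bar q}$.
\end{proof}

\subsection{Optimality conditions}

Let $B$ be a ball and let $\psi\in C^2(\overline B)$ satisfy $|U|\le\psi_+$ on $\partial B$. Define
\begin{equation}\label{eq:cut}
\phi=(|U|-\psi_+)_+1_B,\qquad \ww=-\frac{\phi}{|U|}\,\uu,\qquad Z=B\cap\{U\ne0,\ \psi\le0\},
\end{equation}
and let $W=-\phi U/|U|$. Then $\ww\in H^1_0(E)^J$, and $\uu+\ww$ vanishes on $Z$. Passing from $U$ to $U+W$ reduces the modulus and keeps the direction. Therefore, in $B$,
\[
|\nabla(U+W)|^2-|\nabla U|^2\le-2\nabla\psi_+\cdot\nabla\phi-|\nabla\phi|^2\le-2\nabla\psi\cdot\nabla\phi+|\nabla\psi|^21_Z .
\]
We integrate and use the eigenvalue equations in $\int\nabla U\cdot\nabla W$. This gives
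\begin{equation}\label{eq:cutenergy}
\|\nabla W\|_2^2+\|W\|_1\le\int\phi\,(2\Delta\psi+C)+\int_Z|\nabla\psi|^2 .
\end{equation}
If $\|W\|_1$ is small, the pair $(E\setminus Z,\uu+\ww)$ is admissible, and hence
\begin{equation}\label{eq:cutmin}
\int_ZQ\le\Phi(\uu+\ww)-\Phi(\uu).
\end{equation}

\begin{lemma}\label{le:near}
We have $\{d_F>\tau\}\subset E\subset\{b_F\le C\tau^{1/3}\}$. In particular $E\in\mathcal O$.
\end{lemma}

\begin{proof}
The first inclusion is $\{Q<0\}\subset E$. For the second, fix a radial $\psi_0\in C^2(\overline B_1)$ with these properties: $\psi_0<0$ in $B_{1/2}$; $\psi_0>0$ and $\Delta\psi_0\le-1$ outside $\overline B_{1/2}$; and $\psi_0$ exceeds the bound for $|U|$ in \eqref{eq:sub} on $\partial B_1$.

Let $\ell$ be small and $b_F(y)\ge2\ell$. Use $\psi=\psi_0((\cdot-y)/\ell)$ in $B=B_\ell(y)$, where $Q\ge\ell/\tau$. The right-hand side of \eqref{eq:cutenergy} is at most $C\ell^{-2}|Z|\le C$, and $\|W\|_1\le C\ell^n$. Lemma \ref{le:ritz}(a) and \eqref{eq:cutmin} give
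\[
\ell\tau^{-1}|Z|\le C\ell^{-2}|Z| .
\]
If $\ell$ is a large multiple of $\tau^{1/3}$, then $|Z|=0$. So $U=0$ near $y$, and $y\notin E$ by Lemma \ref{le:exist}(b).
\end{proof}

\begin{proposition}\label{pr:visc}
Let $e$ be a unit vector.
\begin{enumerate}[\rm(a)]
\item If $y\in\overline E$, then $Q(y)\le C(\Dup_eU(y))^2$. Under \eqref{eq:comp} one can take $C=1$.
\item Under \eqref{eq:comp}, if $y\notin E$, then $(\Dlo_eU(y))^2\le Q(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y=0$ and $s=e\cdot z$. For $\theta,\kappa,r>0$ put
\[
\psi^\pm(z)=\theta s\pm\kappa\big(\tfrac12-|z|^2+(n+1)s^2\big),\qquad \psi^\pm_r(z)=r\psi^\pm(z/r).
\]
Then $\Delta\psi_r^\pm=\pm2\kappa/r$ and $\psi_r^\pm(0)=\pm\kappa r/2$.

(a) We may assume that $Q(0)>0$ and $|U|\le(as+o(|z|))_+$. Take $\theta>a$ and $(n+1)\kappa\le\theta-a$. At the points of $\partial B_r$ where $U\ne0$ we have $s\ge-o(r)$, and so $\psi_r^-\ge as+\kappa r/2-o(r)$. Thus for small $r$ we can use $\psi_r^-$ in \eqref{eq:cut}. By Lemma \ref{le:exist}(b), $|Z|>0$. Inequality \eqref{eq:cutenergy} becomes
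\[
\|\nabla W\|_2^2+\|W\|_1\le\int_Z|\nabla\psi_r^-|^2 .
\]
Lemma \ref{le:ritz} and \eqref{eq:cutmin} give $\int_ZQ\le C\int_Z|\nabla\psi^-_r|^2$, with $C=1+o(1)$ under \eqref{eq:comp}. Divide by $|Z|$, and let $r\to0$, then $\kappa\to0$, then $\theta\to a$.

(b) Suppose that $v=\xi\cdot U\ge as_+-a's_--o(|z|)$, with $a'<a$ and $a^2>Q(0)$. Choose $\theta\in(a',a)$ with $\theta^2>Q(0)$. Choose $\kappa$ so small that
\[
(n+1)\kappa\le\min(a-\theta,\theta-a'),\qquad |\nabla\psi^+|^2>Q(0)\ \text{ in }\overline B_1 .
\]
For small $r$ we have $\psi_r^+<v$ on $\partial B_r$. Put $\phi=(\psi_r^+-v)_+1_{B_r}$. Replace $U$ by $U+\phi\xi$, and $E$ by $E\cup\{\phi>0\}$. The weighted Dirichlet integral changes by
\[
2\int\nabla\psi_r^+\cdot\nabla\phi-\int|\nabla\phi|^2=-\frac{4\kappa}r\int\phi-\int|\nabla\phi|^2 .
\]
On $\{\phi>0\}\setminus E$ we have $|\nabla\phi|^2=|\nabla\psi_r^+|^2\ge Q$ a.e. So the last term pays for the increase of $\int Q$.

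In the rest of this proof constants may depend on everything except $r$. By Lemma \ref{le:growth}, $|U(z)|\le C|z|$ near $0$. Hence $\int\phi\ge cr^{n+1}$, and Caccioppoli's inequality gives $\int_{B_r}|\nabla U|^2\le Cr^n$. Therefore $\mathsf K$ changes by $O(r^n)$ and $\mathsf M$ by $O(r^{n+2})$. By Lemma \ref{le:ritz}(b), the total energy changes by at most $-cr^n+o(r^n)$. This contradicts minimality.
\end{proof}

\begin{corollary}\label{co:step}
For every $x$,
\begin{equation}\label{eq:mono}
d_E(x)\ge d_F(x)-\tau,\qquad g(\dist(x,E))\ge g(\dist(x,F))-C\tau .
\end{equation}
Assume \eqref{eq:comp}. If $b_E(x)\neq0$ and $y$ is a foot point of $x$ for $E$, with inner normal $e$, then
\begin{equation}\label{eq:discretelaw}
\begin{aligned}
b_F(x)-b_E(x)&\ge\tau\big((\Dlo_eU(y))^2-1\big)&&\text{if }b_E(x)<0,\\
b_F(x)-b_E(x)&\le\tau\big((\Dup_eU(y))^2-1\big)&&\text{if }b_E(x)>0 .
\end{aligned}
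\end{equation}
\end{corollary}

\begin{proof}
We have $b_F(y)=\tau(Q(y)-1)$ and $|b_F(x)-b_F(y)|\le|b_E(x)|$. So \eqref{eq:discretelaw} follows from Proposition \ref{pr:visc}.

The first inequality in \eqref{eq:mono} follows from Lemma \ref{le:near}. The second is trivial if $r=\dist(x,F)\le C\tau^{1/3}$. Otherwise $r'=\dist(x,E)\ge r/2$ by Lemma \ref{le:near}. At a foot point, Lemma \ref{le:barrier} gives
\begin{equation}\label{eq:outerslope}
\Dup_eU(y)\le C(1+1/r').
\end{equation}
Proposition \ref{pr:visc}(a) then gives $r-r'\le C\tau(1+r^{-2})$. It remains to note that $g'\le C\min(r^2,1)$ on $[0,r]$.
\end{proof}

\section{Estimates for discrete solutions}\label{sec:estimates}

We drop the index $\tau$ and write $b_k,d_k$ for the distance functions of $\Omega^k$. For $k\ge1$ put
\[
\rho_k=\frac{\FF(\Omega^{k-1})-\FF(\Omega^{k+1})}\tau,\qquad H_k=\int_{\Omega^k}\frac{|\uu^k|^2}{d_k^2}.
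\]
We denote by $\rho_\tau(t)$ and $H_\tau(t)$ their values at $k=\lceil t/\tau\rceil$. By minimality,
\begin{equation}\label{eq:energy}
\FF(\Omega^{k+1})+\tau^{-1}\DD(\Omega^{k+1},\Omega^k)\le\FF(\Omega^k),\qquad\text{and so}\qquad\sum_k\tau\rho_k\le2\FF(\Omega_0).
\end{equation}
By Lemma \ref{le:exist}(a), every admissible pair satisfies
\begin{equation}\label{eq:test}
\FF(\Omega^k)-\Phi(\vv)-|A|\le\tau\rho_k+\tau^{-1}\DD(A,\Omega^k).
\end{equation}

\begin{proposition}[Dynamic Hardy inequality]\label{pr:dynhardy}
For all $t,T\ge0$,
\[
\int_t^{t+T}H_\tau\le C(1+T).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:hardy},
\[
c\,\tau H_k\le\int_{\Omega^k}(d_k-d_{k-1}+2\tau)+\int_{\Omega^k}(b_{k-1})_+ .
\]
The first integrand is nonnegative everywhere by \eqref{eq:mono}. So we may extend the first integral to $\Omega^k\cup\Omega^{k-1}$, outside of which $d_k=d_{k-1}=0$. The second integral is at most $\DD(\Omega^k,\Omega^{k-1})\le C\tau$. Hence
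\[
c\,\tau H_k\le\int d_k-\int d_{k-1}+C\tau .
\]
Now sum over $k$ and use $0\le\int d_k\le C$.
\end{proof}

The next lemma takes the place of a perimeter bound.

\begin{lemma}[Boundary layers]\label{le:layer}
Let $k\ge1$, $0<\theta\le1/2$, $s=\theta\tau$ and $L=\{0<d_k\le s\}$. Then $|L|\le C(\tau\rho_k+s)$, and the following hold.
\begin{enumerate}[\rm(a)]
\item If $(A,\vv)$ is admissible, $|b_k|\le s$ a.e.\ on $A\triangle\Omega^k$, and $|A\triangle\Omega^k|\le3|L|$, then
\[
\FF(\Omega^k)-\Phi(\vv)-|A|\le Cs\,(\rho_k/\theta+\theta).
\]
\item $|\Omega^k\setminus\Omega^{k+1}|\le C\tau(\rho_k/\theta+\theta)$.
\item Assume \eqref{eq:comp} and $\|X\|_\infty\le1$. Then, for $\tau$ small depending on $X$,
\[
|\delta\FF(\uu^k,1_{\Omega^k})[X]|\le C(\rho_k/\theta+\theta)+o(1),
\]
where $o(1)\to0$ as $\tau\to0$, uniformly in $k$ and $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $L\cap\{b_{k-1}\ge\tau\}$ has measure at most $\DD(\Omega^k,\Omega^{k-1})/\tau\le\tau\rho_k$. On the remaining part $Z$ of $L$, \eqref{eq:hardy} gives $|\uu^k|\le C_1s$. Let $-w_j$ be the truncation of $u_j^k$ at the levels $\pm C_1s$. Then
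\[
\|w_j\|_1\le Cs,\qquad\|\nabla w_j\|_2^2=-\lambda_j\int u_j^kw_j\le Cs .
\]
Use $(\Omega^k\setminus Z,\uu^k+\ww)$ in \eqref{eq:test}. Lemma \ref{le:ritz}(a) gives $|Z|-Cs\le\tau\rho_k+|Z|/2$. This proves the bound on $|L|$.

Claim (a) follows from \eqref{eq:test}, since $\DD(A,\Omega^k)\le3s|L|$. For (b), note that $|\Omega^k\setminus\Omega^{k+1}|\le|L|+\DD(\Omega^{k+1},\Omega^k)/s$.

For (c), let $\Psi=\mathrm{id}\pm sX$, $A=\Psi(\Omega^k)$ and $\vv=\uu^k\circ\Psi^{-1}$. Then $\Omega^k\setminus A\subset L$ and $A\setminus\Omega^k\subset\Psi(L)$, so (a) applies. A change of variables and Lemma \ref{le:ritz}(b) give
\[
\Phi(\vv)+|A|\le\FF(\Omega^k)\pm s\,\delta\FF(\uu^k,1_{\Omega^k})[X]+o(s).
\]
Combining this with (a) for both signs proves the claim.
\end{proof}

\section{Convergence of the Minimizing Movement scheme}\label{sec:convergence}

\subsection{Proof of Theorem \ref{thm:existence}}

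\emph{Step 1: compactness.}
By \eqref{eq:mono}, the sets $\Omega_\tau(t)$ stay in a fixed ball on bounded time intervals. For each $x$, the functions
\[
d_{\Omega_\tau(t)}(x)+\tau\lceil t/\tau\rceil,\qquad g(\dist(x,\Omega_\tau(t)))+C\tau\lceil t/\tau\rceil
\]
are nondecreasing in $t$. Apply Helly's theorem for $x$ in a countable dense set, and use the Lipschitz bound in $x$. We obtain an element $b$ of $\mathrm{GMM}(\Omega_0)$. Every element inherits the monotonicity in (1). Helly's theorem also provides $\mathcal E$.

Write $d(\cdot,t)=d_{\Omega(t)}$ and $m(t)=\max d(\cdot,t)$. Since $H_k\ge(\max d_k)^{-2}$, Proposition \ref{pr:dynhardy} shows that $m^{-2}$ is locally integrable. If $m(t)=0$ for some $t>0$, then $m(t')\le t-t'$ for $t'<t$, which is impossible. So $\Omega(t)\ne\emptyset$, and (1) is proved.

\emph{Step 2: limits in $H_0^1$ are eigenfunctions.}
Fix $t$. Suppose that, along a subsequence, $\uu_\tau(t)\rightharpoonup\uu$ in $H^1$ and $\lambda_j(\Omega_\tau(t))\to\ell_j$, and that $\uu\in H^1_0(\Omega(t))^J$. Every compact subset of $\Omega(t)$ is eventually contained in $\Omega_\tau(t)$. Therefore $-\Delta u_j=\ell_ju_j$ in $\Omega(t)$, and $\ell_j\le\lambda_j(\Omega(t))$ by the min-max principle. The $u_j$ are orthonormal, so also $\lambda_j(\Omega(t))\le\ell_j$. Thus $\uu\in\UU(\Omega(t))$. The convergence is strong because $\|\nabla u_j\|_2^2=\ell_j$.

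\emph{Step 3: limits belong to $H^1_0$.}
Suppose that $H_\tau(t)\le M$ along a subsequence with $\uu_\tau(t)\rightharpoonup\uu$. Then
\[
\int_{\R^n}\frac{|\uu|^2}{(d(\cdot,t)+\eps)^2}\le M\qquad\text{for every }\eps>0 .
\]
Hence $\uu=0$ a.e.\ outside $\Omega(t)$, and $\uu/d\in L^2(\Omega(t))$. The functions $\uu\min\{(d/\eps-1)_+,1\}$ have compact support in $\Omega(t)$ and converge to $\uu$ in $H^1$ as $\eps\to0$. So Step 2 applies.

Let $\eta_\tau(t)$ be the $H^1$ distance from $\uu_\tau(t)$ to $H^1_0(\Omega(t))^J$. It is a Borel function of $t$, being an infimum over countably many test functions. We have just shown that $\eta_\tau1_{\{H_\tau\le M\}}\to0$ for every $t>0$. By Proposition \ref{pr:dynhardy}, $|\{H_\tau>M\}\cap(0,T)|\le C(1+T)/M$. Thus $\eta_\tau\to0$ locally in measure, and a.e.\ along a subsequence. At the times where $\eta_\tau(t)\to0$, Step 2 gives (2).

Finally, $|\Omega(t)|\le\liminf|\Omega_\tau(t)|\le\limsup|\Omega_\tau(t)|\le|K(t)|$. Together with (2), this gives (3). \qed

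\subsection{Proof of Theorem \ref{thm:law}}

Fix $x$. By Theorem \ref{thm:existence}(1), $b(x,\cdot)$ has countably many discontinuities and is differentiable a.e.\ where it is nonzero. Let $t_0$ be a continuity point with $b(x,t_0)\neq0$. By \eqref{eq:mono} there is an interval $I$ around $t_0$ on which, for small $\tau$, $b_{\Omega_\tau(t)}(x)$ has the sign of $b(x,t_0)$ and stays away from zero. It suffices to argue on one such interval. Choose a foot point of $x$ at each step.

In the negative case, let $\alpha_\tau(t)$ be the lower slope in \eqref{eq:discretelaw}, and put $\alpha=\liminf_\tau\alpha_\tau$. Summing over the steps and using Fatou's lemma,
\[
b(x,t_1)-b(x,t_2)\ge\int_{t_1}^{t_2}(\alpha^2-1)\qquad\text{for }t_1<t_2\text{ in }I .
\]
Hence $\alpha$ is finite and $-\partial_tb\ge\alpha^2-1$ a.e.\ in $I$. For a.e.\ $t$, choose a subsequence which realizes the lower limit and along which the foot points and $\uu_\tau(t)$ converge. The limits are a foot point $y$ and some $\uu\in\UU(\Omega(t))$. Lemma \ref{le:semi} gives $\alpha(t)\ge\Dlo_eU(y)$.

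In the positive case use the upper slopes and their upper limit. They are bounded by \eqref{eq:outerslope}, so Fatou's lemma applies in the opposite direction, and the argument is the same. \qed

\medskip
The proof shows that $\uu$ can be taken to be a limit point of $\uu_\tau(t)$.

\subsection{Proof of Theorem \ref{thm:classical}}

Constants may now depend on the classical solution. For a smooth set $S$ and small $|\delta|$ put $S_\delta=\{b_S<\delta\}$. Then $b_{S_\delta}=b_S-\delta$. So, for small $\delta\ge0$, $\|b_E-b_S\|_\infty\le\delta$ if and only if $S_{-\delta}\subset E\subset S_\delta$.

Let $\delta_k=\|b_k-b_{S(k\tau)}\|_\infty$, and suppose that $\delta_k$ is below a small fixed threshold. Write $E=\Omega^{k+1}$, $S=S((k+1)\tau)$ and $\delta=\delta_{k+1}$. By Lemma \ref{le:near}, $\delta\le\delta_k+C\tau^{1/3}$ is small too. If $\delta>0$, one of two cases occurs:
\begin{itemize}
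\item \emph{outer case}: there is $y\in\overline E\cap\partial S^*$, where $S^*=S_\delta$;
\item \emph{inner case}: there is $y\in\partial S^*\setminus E$, where $S^*=S_{-\delta}$.
\end{itemize}
Let $e$ be the inner normal of $S^*$ at $y$. Let $U^*$ be the weighted eigenfunctions of $S^*$, and $a=|\nabla U^*(y)|$. Hopf's lemma for the first eigenfunction gives $a\ge c$. We claim that, in the outer and the inner case respectively,
\begin{equation}\label{eq:claim}
(\Dup_eU(y))^2\le a^2+C\delta,\qquad (\Dlo_eU(y))^2\ge a^2-C\delta .
\end{equation}

The claim implies the theorem. Indeed, $S(t)$ solves \eqref{eq:law}, and simple eigenpairs of $S_\delta$ depend smoothly on $\delta$. Hence
\[
b_{S(k\tau)}(y)=\pm\delta+\tau(a^2-1)+O(\tau\delta+\tau^2),
\]
with the plus sign in the outer case. This differs from $b_k(y)=\tau(Q(y)-1)$ by at most $\delta_k$. Proposition \ref{pr:visc} and \eqref{eq:claim} give $\delta_{k+1}\le\delta_k+C\tau(\delta_{k+1}+\tau)$. Since $\delta_0=0$, induction yields $\delta_k\le C\tau$.

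\emph{Step 1: closeness of the eigenfunctions.}
By monotonicity, $|\lambda_j(E)-\lambda_j(S_{\pm\delta})|\le C\delta$. By \eqref{eq:sub}, $|U|$ is bounded by a multiple of the torsion function of $S_\delta$. So $|U|\le C\delta$ outside $S_{-\delta}$. In $S_{-\delta}$ write $u_j=h+\tilde u$, with $h$ harmonic, $|h|\le C\delta$, and $\tilde u\in H^1_0(S_{-\delta})$. Then $|\Delta\tilde u+\lambda_j(S_{-\delta})\tilde u|\le C\delta$. Since the eigenvalue is simple, elliptic estimates and the normalization show that $\tilde u$ is uniformly $C\delta$-close to a normalized $j$-th eigenfunction. After a choice of signs, $|U-U^*|\le C\delta$.

\emph{Step 2: barriers.}
Extend $U^*$ smoothly across $\partial S^*$. Put
\[
\xi=\partial_eU^*(y)/a,\qquad v=\xi\cdot U,\qquad v^*=\xi\cdot U^*,\qquad\beta=-b_{S^*}.
\]
In a small ball $B$ centred at $y$, of fixed radius, we have $c\le v^*/\beta\le C$. In $E\cap B$ we have $\beta\ge-2\delta$ and $|v-v^*|+|\Delta(v-v^*)|\le C\delta$. Let
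\[
\zeta(z)=|z-y|^2+\beta-C_1\beta^2 .
\]
Take $C_1$ large, and then shrink $B$ so that $C_1|\beta|\le1/2$ in $B$. Then $\Delta\zeta\le-1$ and $\zeta\ge|z-y|^2-2\beta_-$ in $B$. In particular $\zeta\ge c$ on $\overline E\cap\partial B$ for small $\delta$. Below, $C_2$ is a large constant.

In the outer case, $v^*+C_2\delta\zeta\ge0$ in $\overline{S^*}\cap B$. The maximum principle in $E\cap B$ gives $v\le v^*+C_2\delta\zeta$ there. So $\Dup_ev_+(y)\le a+C_2\delta$. Now let $w$ be $v_-$, or $|\xi'\cdot U|$ for a unit vector $\xi'\perp\xi$. Since $\xi'\cdot U^*=O(|z-y|^2)$, we have $w\le C\delta$ in $B_{3\sqrt\delta}(y)$. Lemma \ref{le:barrier}, with radius $\sqrt\delta$, gives $\Dup_ew(y)\le C\sqrt\delta$. Summing the squares proves the first half of \eqref{eq:claim}.

In the inner case, $\psi=v^*-C_2\delta\zeta$ is nonpositive in $B\setminus S^*$ for small $\delta$. The maximum principle in $E\cap B$ gives $v\ge\psi$ in $B$. Moreover $\psi\ge0$ in $B_{\sqrt\delta}(y+\sqrt\delta\,e)$, and $v_-\le C\delta$ in $B$. Lemma \ref{le:barrier} gives $\Dup_{-e}v_-(y)\le C\sqrt\delta$. Hence
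\[
v(y+z)\ge(a-C_2\delta)s_+-C\sqrt\delta\,s_--o(|z|),
\]
which proves the second half. \qed

\subsection{Proof of Theorem \ref{thm:critical}}

Let $\rho=\liminf_\tau\rho_\tau$. Its integral is bounded by \eqref{eq:energy} and Fatou's lemma. For a.e.\ $t$, take a subsequence along which $\rho_\tau(t)\to\rho(t)$, $\uu_\tau(t)\to\uu$ in $H^1$, and $1_{\Omega_\tau(t)}\to\chi$ weakly$^*$. Pass to the limit in Lemma \ref{le:layer}(c) and optimize over $\theta\in(0,1/2]$. \qed

\section{Long-time behaviour for the first eigenvalue}\label{sec:balls}

Now $\FF=\lambda_1+|\cdot|$, and we choose the eigenfunctions nonnegative. Fix $R$ with $\Omega_0\subset B_R$. Constants may also depend on $R$.

\subsection{Confinement}

\begin{lemma}\label{le:confine}
All the sets $\Omega^k_\tau$ lie in a fixed ball $B_{R_0}$.
\end{lemma}

\begin{proof}
Write $x\succ y$ if $|x|^2-|y|^2>2R|x-y|$. This means that $y=\sigma x$ and $x\in H$, where $\sigma$ is the reflection across the boundary of a half-space $H=\{z\cdot e>a\}$ with $a>R$. We prove by induction that
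\begin{equation}\label{eq:reflect}
x\in\Omega^k,\quad x\succ y\quad\Longrightarrow\quad y\in\Omega^k .
\end{equation}
For $k=0$ there is no such pair.

Suppose that $F=\Omega^k$ satisfies \eqref{eq:reflect}. Reflecting nearest points shows that $b_F(y)\le b_F(x)$ whenever $x\succ y$. The inequality is strict. Indeed, $x\succ z\succ y$ for all $z$ in a small ball centred on the segment $[x,y]$, close to $x$. Equality would make $b_F$ constant on this ball, which is impossible.

Let $E=\Omega^{k+1}$. Polarize $E$ and its eigenfunction towards the complement of $H$. This preserves the measure and the Rayleigh quotient, and changes $\int_Eb_F$ by
\[
\int_Z(b_F\circ\sigma-b_F),\qquad Z=\{x\in E\cap H:\sigma x\notin E\}.
\]
Minimality forces $|Z|=0$. Since $E$ is saturated, $\sigma(E\cap H)\subset E$. This is \eqref{eq:reflect} for $E$.

If $x\in\Omega^k$, \eqref{eq:reflect} gives $B_{|x|-2R}\subset\Omega^k$. As $|\Omega^k|\le\FF(\Omega_0)$, the lemma follows.
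\end{proof}

\subsection{Limits of almost critical sets}

We recall the properties of the continuous Steiner symmetrization \cite[Sections 2--3]{Brock}. For $s\ge0$ it is a monotone, measure preserving map $M\mapsto M^s$ on subsets of $\R$ of finite measure, taken up to null sets, with
\[
(\gamma-l,\gamma+l)^s=(e^{-s}\gamma-l,\ e^{-s}\gamma+l).
\]
In $\R^n\ni(x',x_n)$ it acts on each line $x'=\text{const}$. It acts on functions $v\ge0$ through their superlevel sets, so it commutes with truncations and preserves the $L^2$ norm. For compactly supported $v\in H^1$ we have $v^s\in H^1$, and the P\'olya--Szeg\H o inequality holds line by line:
\begin{equation}\label{eq:PS}
\int_\R|\nabla v^s|^2\,dx_n\le\int_\R|\nabla v|^2\,dx_n\qquad\text{for a.e.\ }x'.
\end{equation}
For $\partial_n$ this is the one-dimensional inequality. For the other derivatives it follows from the contraction property in $L^2(\R)$, applied to difference quotients.

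We need two consequences. By monotonicity and preservation of measure, $(M_1\cup M_2)^s=M_1^s\cup M_2^s$ whenever $M_1^s$ and $M_2^s$ are disjoint. Also, subintervals of $(-R_0,R_0)$ move by at most $R_0s$. Hence for open $A\subset B_{R_0}$ we have $|b_A|\le R_0s$ a.e.\ on $A\triangle A^s$, and
\[
|A\triangle A^s|=2|A\setminus A^s|\le2|\{0<d_A\le R_0s\}| .
\]

\begin{proposition}\label{pr:rigid}
Let $A_m=\Omega_{\tau_m}^{k_m}$, with eigenfunctions $u_m$. Suppose that $\tau_m\to0$, and that the corresponding dissipation rates $\rho_m$ tend to $0$. Suppose also that $d_{A_m}\to d_A$ uniformly and $u_m\to u$ in $H^1$, where $A$ is open and $u\in H^1_0(A)$. Then there is a union $G$ of $N$ disjoint open balls of radius $r_N$ such that
\[
|A_m\triangle G|\to0,\qquad\FF(A_m)\to e_N .
\]
Moreover $u=u_G$, the nonnegative first eigenfunction of $G$ with $|\nabla u_G|=1$ on the boundary of each ball.
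\end{proposition}

\begin{proof}
The limit solves $-\Delta u=\lambda u$ in $A$, with $\lambda=\lim\lambda_1(A_m)$, and $u_m\to u$ in $C^2_{\rm loc}(A)$. Put $\theta_m=\sqrt{\rho_m}+1/m$ and $s_m=\theta_m\tau_m/R_0$. Apply Lemma \ref{le:layer}(a) to the pair $(A_m^{s_m},u_m^{s_m})$. For any choice of the direction $x_n$ we get
\begin{equation}\label{eq:nogain}
\int|\nabla u_m|^2-\int|\nabla u_m^{s_m}|^2\le o(s_m).
\end{equation}
Let $P$ be a component of $A$ on which $u>0$. We show in three steps that $P$ is a ball, up to a null set.

\emph{Step 1: the midpoints are locally constant.}
On a.e.\ line parallel to the $x_n$-axis, $u1_P$ is continuous and vanishes outside $P$. Take such a line $x'=x_0'$ meeting $P$, and a component of its intersection with $P$. By Sard's theorem this component contains a segment $\Sigma$ such that $u=t_0>0$ and $\partial_nu\ne0$ at the end points, and $u>t_0$ in between.

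Let $I$ be a slightly larger interval. For $(x',t)$ in a small box $\Pi=\omega\times(t_0-\eta,t_0+\eta)$ around $(x_0',t_0)$, the implicit function theorem gives
\[
\{x_n\in I:u(x',x_n)>t\}=(\gamma-l,\gamma+l).
\]
Here $\gamma,l$ are smooth in $\overline\Pi$ and $|\partial_t\gamma|<-\partial_tl$. These intervals stay at a positive distance from the end points of $I$. The same is true for $u_m$, with functions $\gamma_m,l_m$ converging to $\gamma,l$ in $C^1(\overline\Pi)$.

Split $u_m$ by truncation at the levels $t_0\pm\eta$. Over $\omega$, split the middle piece into its parts inside and outside $I$. For small $s$, independent of $m$, these two parts are symmetrized separately. By \eqref{eq:PS} no piece gains energy. So the left-hand side of \eqref{eq:nogain} is at least the energy lost by the part in $\omega\times I$.

With $x'$ and $t$ as variables, the energy of this part after symmetrization for time $s$ is
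\[
\int_\Pi\Big(f(-\nabla l_m+e^{-s}\nabla\gamma_m)+f(-\nabla l_m-e^{-s}\nabla\gamma_m)\Big),\qquad f(q',q_t)=\frac{1+|q'|^2}{q_t}.
\]
Divide \eqref{eq:nogain} by $s_m$ and pass to the limit:
\[
\int_\Pi\big(\nabla f(-\nabla l+\nabla\gamma)-\nabla f(-\nabla l-\nabla\gamma)\big)\cdot\nabla\gamma\le0 .
\]
The function $f$ is strictly convex on $\{q_t>0\}$. Hence $\gamma$ is constant in $\Pi$.

\emph{Step 2: symmetry.}
Let $\sigma$ be the reflection across $\{x_n=\gamma\}$, and let $P'$ be the component of $P\cap\sigma P$ containing $\Sigma$. By Step 1, $u=u\circ\sigma$ near the end points of $\Sigma$. By analyticity this holds in $P'$. The minimum of $u1_P$ and its reflection belongs to $H^1_0(P\cap\sigma P)$, so $u1_{P'}\in H^1(\R^n)$. Since $u$ is smooth and positive in $P$, it follows that $1_{P'}\in H^1_{\rm loc}(P)$. Thus $P'=P$ up to a null set, and $u1_P$ is symmetric under $\sigma$.

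\emph{Step 3: the components are balls.}
The hyperplane of symmetry contains the barycentre $z$ of $u1_P$, and its direction is arbitrary. So $u1_P$ is radial about $z$. Up to a null set, the connected set $P$ is then a ball or an annulus. In an annulus with positive inner radius, a generic line through the hole would give a segment $\Sigma$ with $\gamma\neq z_n$, which is impossible. So $u1_P$ is a first eigenfunction of a ball with eigenvalue $\lambda$.

\emph{Step 4: conclusion.}
These balls are disjoint and have the same radius, so their number $N$ is finite. Call them $B^i$, and let $\alpha_i$ be the value of $|\nabla u|$ on $\partial B^i$. Let $\chi$ be a weak$^*$ limit point of $1_{A_m}$. Lemma \ref{le:layer}(c) with $\theta=\theta_m$ gives $\delta\FF(u,\chi)=0$. Integrating by parts in each ball,
\[
\int\Big(\chi-\sum_i\alpha_i^21_{B^i}\Big)\dv X=0\qquad\text{for every }X .
\]
Since $\chi$ has compact support, $\chi=\sum_i\alpha_i^21_{B^i}$. But $\chi=1$ a.e.\ in $A$, which contains almost all of each $B^i$. So $\alpha_i=1$ and $\chi=1_G$, where $G=\bigcup_iB^i$. Hence $1_{A_m}\to1_G$ in $L^1$. Choosing $X(x)=x$ near $\overline G$ gives $2\lambda=n|G|$. This determines the radius $r_N$ and the energy $e_N$.
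\end{proof}

\subsection{Proof of Theorem \ref{thm:balls}}

Let $\mathcal E_\infty=\lim_{t\to\infty}\mathcal E(t)$, and let $t_m\to\infty$. Choose $\tau_m\to0$ in the sequence defining $b$, so small that each of the following is at most $1/m$:
\begin{gather*}
\|b_{\Omega_{\tau_m}(t_m)}-b(\cdot,t_m)\|_\infty,\qquad
|\Omega(t_m)\setminus\Omega_{\tau_m}(t_m)|,\qquad
\lambda_1(\Omega_{\tau_m}(t_m))-\lambda_1(\Omega(t_m)),\\
|\FF(\Omega_{\tau_m}(t))-\mathcal E(t)|\quad\text{for }t=t_m/2\text{ and }t=2t_m .
\end{gather*}
Consider the shifted discrete solutions $A_m(t)=\Omega_{\tau_m}(\tau_m\lceil t_m/\tau_m\rceil+t)$, with eigenfunctions $u_m(t)$ and dissipation rates $\rho_m(t)$. Then $\FF(A_m(t))\to\mathcal E_\infty$ for every $t\in\R$, so $\rho_m\to0$ in $L^1_{\rm loc}(\R)$.

All our estimates are invariant under time shifts, and Lemma \ref{le:confine} holds. So the proofs of Theorems \ref{thm:existence} and \ref{thm:law} apply to $A_m$. Along a subsequence they give a limit $\tilde b$ on $\R^n\times\R$, with sets $\tilde\Omega(t)$ and $\tilde K(t)$. We have $\tilde b(\cdot,0)=\lim b(\cdot,t_m)$. Call $t$ \emph{good} if $\rho_m(t)\to0$ and Theorem \ref{thm:existence}(2) holds at $t$. Along a further subsequence, a.e.\ $t$ is good.

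\emph{Step 1: the balls do not move.}
Sum Lemma \ref{le:layer}(b) over the steps, and let $m\to\infty$, then $\theta\to0$. This gives
\begin{equation}\label{eq:still}
|A_m(t)\setminus A_m(t')|\to0\qquad\text{for all }t<t'.
\end{equation}
At a good time, every subsequence has a further subsequence to which Proposition \ref{pr:rigid} applies. In particular $\mathcal E_\infty=e_N$, which determines $N$. Pass to a subsequence for which $A_m(t)\to G$ in measure at one good time. By \eqref{eq:still}, any limit at another good time contains $G$ or is contained in it. Having the same measure, it equals $G$.

Thus $A_m(t)\to G$ and $u_m(t)\to u_G$ at all good times. Using \eqref{eq:still} with good times on both sides of $0$, we get $A_m(0)\to G$ in measure. Therefore $\lambda_1(A_m(0))\to e_N-|G|=\lambda_1(G)$.

\emph{Step 2: the inner set.}
At good times $\tilde\Omega(t)\subset G$, and the two sets agree up to a null set, because $u_G\in H^1_0(\tilde\Omega(t))$. The law of motion holds for $\tilde b$ with $U=u_G$. At a point $y\in G$ we have $u_G(y)>0$, so $\Dlo_eu_G(y)=\infty$. Hence, for each $x$ and a.e.\ $t$ with $x\in\tilde\Omega(t)$, some foot point of $x$ lies outside $G$. This means that $d_{\tilde\Omega(t)}(x)=d_G(x)$.

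By Fubini's theorem and continuity in $x$, $d_{\tilde\Omega(t)}=d_G$ for a.e.\ $t$. Since $d_{\tilde\Omega(t)}+t$ is monotone, this holds for every $t$. Taking $t=0$ gives $d_{\Omega(t_m)}\to d_G$. Together with Step 1 and the choice of $\tau_m$, this yields $|\Omega(t_m)\triangle G|\to0$ and $\lambda_1(\Omega(t_m))\to\lambda_1(G)$. As the sequence $t_m$ was arbitrary, $\FF(\Omega(t))\to e_N$.

\emph{Step 3: the outer set when $N=1$.}
Fix $|x|\ge R_0+1$ and put $h(t)=b_G(x)-\tilde b(x,t)$. This function is bounded and nonnegative. By Theorem \ref{thm:existence}(1), $h(t)-C_xt$ is nonincreasing for some constant $C_x$. Where $h>0$, the foot points lie outside $\overline G$, and there $\Dup_eu_G=0$. So $h'\le-1$ a.e.\ on $\{h>0\}$, while $h'=0$ a.e.\ on $\{h=0\}$.

Thus $h$ is nonincreasing. If $h(t_0)>0$, then $h(t)\ge t_0-t$ for all $t<t_0$, which contradicts boundedness. So $h\equiv0$, and $\tilde K(0)$ avoids all the balls $B_{b_G(x)}(x)$ with $|x|\ge R_0+1$. Since $G$ is a ball, these cover $\R^n\setminus\overline G$. Hence $\tilde K(0)=\overline G$ and $b(\cdot,t_m)\to b_G$ uniformly.

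Finally, $e_N=\mathcal E_\infty\le\FF(\Omega_0)$. So $\FF(\Omega_0)<e_2$ forces $N=1$. \qed

\appendix

\section{Perturbation of Ritz values}

\begin{lemma}\label{le:ritz}
Let $\FF(A)\le\FF(\Omega_0)$, $\uu\in\UU(A)$ and $\mathsf L=\operatorname{diag}\bl(A)$.
\begin{enumerate}[\rm(a)]
\item Let $\ww\in H^1_0(A)^J$ with $|\ww|\le|\uu|$. Put $W=(\sqrt{p_i}\,w_i)_i$ and $\eps=\|\nabla W\|_2^2+\|W\|_1$. If $\|W\|_1\le c$ and $\|\nabla W\|_2\le C_0$, then
\[
\Phi(\uu+\ww)\le\Phi(\uu)+C\eps,
\]
where $C$ depends also on $C_0$.
\item Assume \eqref{eq:comp}. For any system $\vv$, uniformly in $A$ and $\uu$,
\[
\Phi(\vv)\le\Phi(\uu)+\sum_ip_i(\mathsf K_{ii}-\lambda_i\mathsf M_{ii})+o(|\mathsf K-\mathsf L|+|\mathsf M-I|).
\]
In particular, in {\rm(a)} we have $\Phi(\uu+\ww)\le\Phi(\uu)+\|\nabla W\|_2^2+o(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\vv=\uu+\ww$, the eigenvalue equations give
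\[
|\mathsf M-I|\le C\|W\|_1,\qquad|\mathsf K-\mathsf L|\le C\eps,\qquad\mathsf K_{ii}-\lambda_i\mathsf M_{ii}\le\|\nabla w_i\|_2^2 .
\]
The Ritz values stay in a compact subset of $\Lambda^J$ and are Lipschitz functions of $(\mathsf K,\mathsf M)$. This proves (a), and reduces the last claim to the first part of (b).

Write $\mathsf M^{-1/2}\mathsf K\mathsf M^{-1/2}=\mathsf L+\mathsf H$. Up to quadratic terms, $\mathsf H_{ii}=\mathsf K_{ii}-\lambda_i\mathsf M_{ii}$. Let $\sigma_k$ denote the sum of the $k$ smallest eigenvalues, and put
\[
R_k=\sigma_k(\mathsf L)+\sum_{i\le k}\mathsf H_{ii}-\sigma_k(\mathsf L+\mathsf H).
\]
Then $R_J=0$, and a summation by parts gives
\[
\Phi(\vv)-\Phi(\uu)=\sum_ip_i\mathsf H_{ii}+\sum_{k<J}(p_{k+1}-p_k)R_k+o(|\mathsf H|).
\]
Recall that $\sigma_k(\mathsf N)$ is the minimum of $\tr(\mathsf P\mathsf N)$ over orthogonal projections $\mathsf P$ of rank $k$. Let $\mathsf P_0$ project on the first $k$ coordinates, and let $g_k=\lambda_{k+1}-\lambda_k$. Then $\tr((\mathsf P-\mathsf P_0)\mathsf L)\ge g_k|\mathsf P-\mathsf P_0|^2/2$. Hence
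\[
0\le R_k\le C\min(|\mathsf H|,\ |\mathsf H|^2/g_k).
\]
By \eqref{eq:comp} and compactness, $(p_{k+1}-p_k)_+\to0$ uniformly as $g_k\to0$. Distinguishing the cases $g_k\le|\mathsf H|^{1/2}$ and $g_k>|\mathsf H|^{1/2}$, we get $(p_{k+1}-p_k)R_k\le o(|\mathsf H|)$ uniformly.
\end{proof}

\section{Barriers and semicontinuity of the slopes}

\begin{lemma}\label{le:barrier}
Let $w\ge0$ be continuous, with $\Delta w\ge-C$, and let $0<\eta,r\le1$. Suppose that $w=0$ in $B_r(y-re)$ and $w\le M$ in $B_{(1+\eta)r}(y-re)$. Then
\[
\Dup_ew(y)\le(1+C\eta)\frac M{\eta r}+Cr .
\]
\end{lemma}

\begin{proof}
In the shell between the two spheres, $w$ lies below the radial solution of $-\Delta\psi=C$ with boundary values $0$ and $M$. Its derivative on the inner sphere satisfies the stated bound.
\end{proof}

\begin{lemma}\label{le:semi}
Let $E_m$ be sets produced by the scheme, with $b_{E_m}\to b$ uniformly and $U_m\to U$ in $L^2$. Let $b(x)\ne0$, and let $y_m\to y$ be foot points of $x$, with inner normals $e_m\to e$. Then
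\begin{align*}
\limsup_m\Dup_{e_m}U_m(y_m)&\le\Dup_eU(y)&&\text{if }b(x)>0,\\
\liminf_m\Dlo_{e_m}U_m(y_m)&\ge\Dlo_eU(y)&&\text{if }b(x)<0 .
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:sub} and the mean value inequality, an upper bound for $|U|$ or $(\xi\cdot U)_-$ near a compact set holds on that set for $U_m$, up to an error that vanishes as $m\to\infty$. Below we first fix a small $\eta$, then take $r$ small, and finally $m$ large.

Let $b(x)>0$ and $|U(y+z)|\le(as+o(|z|))_+$. Then $|U_m|\le a\eta r+o(r)$ in $B_{(1+\eta)r}(y_m-re_m)$, and $U_m=0$ in $B_r(y_m-re_m)$. Lemma \ref{le:barrier} gives the first claim.

Let $b(x)<0$ and $\xi\cdot U(y+z)\ge as_+-a's_--o(|z|)$. Fix $a''\in(a',a)$, and put $v_m=\xi\cdot U_m$ and $z_m=y_m+re_m$. Then $B_r(z_m)\subset E_m$. By interior convergence and by the first observation, respectively,
\[
v_m\ge a\eta r-o(r)\ \text{ in }\overline B_{(1-\eta)r}(z_m),\qquad
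v_m\ge-a'\eta r-o(r)\ \text{ in }\overline B_{(1+\eta)r}(z_m).
\]
In the shell between these spheres, let $\psi$ be the radial solution of $\Delta\psi=C$ which vanishes on $\partial B_r(z_m)$ with radial derivative $-a''$. Here $C$ bounds $|\Delta v_m|$ in $E_m$. Then
\[
\psi(z)=a''(1+O(\eta))(r-|z-z_m|).
\]
So $\psi\le v_m$ on both spheres, and $\psi\le0=v_m$ in the part of the shell outside $E_m$. By the maximum principle, $\psi\le v_m$ in the shell.

In particular $v_m\ge0$ in $B_r(z_m)$. Lemma \ref{le:barrier} now shows that $\Dup_{-e_m}(v_m)_-(y_m)<a''$. Together with $v_m\ge\psi$, this gives $\Dlo_{e_m}U_m(y_m)\ge a''$. Since $a''<a$ was arbitrary, the second claim follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ATW} F.~Almgren, J.~E.~Taylor, L.~Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993).
\bibitem{AC} H.~W.~Alt, L.~A.~Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).
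\bibitem{BHP} T.~Brian\c con, M.~Hayouni, M.~Pierre, \emph{Lipschitz continuity of state functions in some optimal shaping}, Calc. Var. PDE 23 (2005).
\bibitem{Brock} F.~Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).
\bibitem{BH} F.~Brock, A.~Henrot, \emph{A symmetry result for an overdetermined elliptic problem using continuous rearrangement and domain derivative}, Rend. Circ. Mat. Palermo 51 (2002).
\bibitem{BBS} D.~Bucur, G.~Buttazzo, U.~Stefanelli, \emph{Shape flows for spectral optimization problems}, Interfaces Free Bound. 14 (2012).
\bibitem{BMPV} D.~Bucur, D.~Mazzoleni, A.~Pratelli, B.~Velichkov, \emph{Lipschitz regularity of the eigenfunctions on optimal domains}, Arch. Ration. Mech. Anal. 216 (2015).
\bibitem{CJK} L.~A.~Caffarelli, D.~Jerison, C.~E.~Kenig, \emph{Some new monotonicity theorems with applications to free boundary problems}, Ann. of Math. 155 (2002).
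\bibitem{CL} P.~Cardaliaguet, O.~Ley, \emph{On the energy of a flow arising in shape optimization}, Interfaces Free Bound. 10 (2008).
\bibitem{CHVY} J.~A.~Carrillo, S.~Hittmeir, B.~Volzone, Y.~Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019).
\bibitem{CMP} A.~Chambolle, M.~Morini, M.~Ponsiglione, \emph{Existence and uniqueness for a crystalline mean curvature flow}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{DMNV} G.~Do\u gan, P.~Morin, R.~H.~Nochetto, M.~Verani, \emph{Discrete gradient flows for shape optimization and applications}, Comput. Methods Appl. Mech. Engrg. 196 (2007).
\bibitem{Feldman} W.~M.~Feldman, \emph{Stability of Serrin's problem and dynamic stability of a model for contact angle motion}, SIAM J. Math. Anal. 50 (2018).
\bibitem{FK} W.~M.~Feldman, I.~C.~Kim, \emph{Dynamic stability of equilibrium capillary drops}, Arch. Ration. Mech. Anal. 211 (2014).
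\bibitem{GK} N.~Grunewald, I.~Kim, \emph{A variational approach to a quasi-static droplet model}, Calc. Var. PDE 41 (2011).
\bibitem{Henrot} A.~Henrot (ed.), \emph{Shape Optimization and Spectral Theory}, De Gruyter, 2017.
\bibitem{Holle} Y.~Holle, \emph{Gradient flows for Dirichlet eigenvalues}, arXiv:2003.01671.
\bibitem{JN} V.~Julin, J.~Niinikoski, \emph{Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow in 3D}, Anal. PDE 16 (2023).
\bibitem{KL} D.~Kriventsov, F.~Lin, \emph{Regularity for shape optimizers: the nondegenerate case}, Comm. Pure Appl. Math. 71 (2018).
\bibitem{LS} S.~Luckhaus, T.~Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. PDE 3 (1995).
\bibitem{MS} D.~Mazzoleni, G.~Savar\'e, \emph{$L^2$-gradient flows of spectral functionals}, arXiv preprint, 2022.
\bibitem{MTV} D.~Mazzoleni, S.~Terracini, B.~Velichkov, \emph{Regularity of the optimal sets for some spectral functionals}, Geom. Funct. Anal. 27 (2017).
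\bibitem{Oudet} \'E.~Oudet, \emph{Numerical minimization of eigenmodes of a membrane with respect to the domain}, ESAIM Control Optim. Calc. Var. 10 (2004).
\bibitem{Soner} H.~M.~Soner, \emph{Motion of a set by the curvature of its boundary}, J. Differential Equations 101 (1993).
\end{thebibliography}

\end{document}
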